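\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,mathtools}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\begin{document}
\title[The analytic threshold for invariant graphs]{Analyticity as the Threshold for Irregular Invariant Graphs of Area-Preserving Twist Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an invariant circle of a real-analytic area-preserving twist map is $C^1$ and carries minimal dynamics whenever its rotation number lies in a universal dense $G_\delta$ set. Analyticity cannot be weakened. Every larger Denjoy--Carleman class, quasianalytic or not, contains twist maps with a nondifferentiable invariant circle whose rotation number lies in the same set. The dynamics on that circle can be chosen to be minimal or to have a wandering interval.
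\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

By Birkhoff's theorem, an invariant essential circle of an area-preserving twist map is a Lipschitz graph \cite[Chap.~I]{Her}. This is too little regularity for Denjoy's theorem, however smooth the map may be. When the rotation number is irrational, one may therefore ask whether the graph can fail to be $C^1$, and whether it can contain a wandering interval. Mather posed both questions for each class of regularity, the real-analytic class included \cite[Problems~3.1.1 and~3.1.3]{MY}. Fayad and Krikorian asked for a non-$C^1$ graph with minimal dynamics \cite[Question~26]{FK}.

The answers obtained so far are examples. Herman found graphs with wandering intervals for $C^{3-\varepsilon}$ maps \cite[Chap.~III]{Her}. Arnaud found nondifferentiable ones for $C^1$ and $C^2$ maps \cite{Ar11,Ar14}, and Avila and Fayad obtained minimal dynamics for a $C^1$ map \cite{AF}. Wang recently reached the class $C^\infty$, with a graph that has wandering intervals and is nondifferentiable along one orbit \cite{W1,W2}. His construction uses cutoff functions, and it leaves the minimal case and the analytic case open. In the other direction, Arnaud proved that the graph is $C^1$ if its dynamics is bi-Lipschitz conjugate to a rotation \cite{Ar09}. That result does not distinguish analytic maps from smooth ones.

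Circle homeomorphisms provide a comparison. Hall's $C^\infty$ example has a wandering interval \cite{Hall}, whereas Yoccoz showed that no analytic example exists \cite{Yoc}. The difference there comes from flat critical points, which are absent from every quasianalytic class. We show that twist maps also have such a dichotomy, but that the dividing line is analyticity itself.

Three difficulties have to be overcome.
\begin{itemize}[leftmargin=*,itemsep=.4em]
\item \emph{An irrational graph need not be analytic.} It has no complex extension on which to make estimates. Analyticity of the map must enter through another object.
\item \emph{Quasianalytic classes contain no cutoff functions.} A perturbation cannot be confined to a wandering interval. It must still preserve an invariant graph exactly.
\item \emph{A corner must survive a change of rotation number.} It has to be handed from one periodic orbit to the next with an arbitrarily small loss of angle.
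\end{itemize}

\vspace{1ex}\paragraph{\bf Main results.}
Let $\T=\R/\Z$. A \emph{twist map} is an area-preserving diffeomorphism $(x,y)\mapsto(x',y')$ of $\T\times\R$, or of an annulus in it, which is homotopic to the identity and satisfies $\partial x'/\partial y>0$. An \emph{invariant graph} is the invariant graph of a Lipschitz function $u:\T\to\R$. We write $g$ for a lift of the induced circle homeomorphism.

\begin{theorem}[Analytic maps]\label{thm:A}
There is a function $\varepsilon:\mathbb N\to(0,1]$ with the following property. Let $\mathcal L$ be the dense $G_\delta$ set of irrational numbers $\alpha$ such that
\begin{equation}\label{eq:L}
 |\alpha-p/q|<\varepsilon(q)
\end{equation}
for infinitely many reduced fractions $p/q$. If an invariant graph of a real-analytic twist map has rotation number $\alpha\in\mathcal L$, then the graph is $C^1$ and $g$ is topologically conjugate to a rotation. Moreover, $\|\log Dg^q\|_\infty$ is bounded along the denominators in \eqref{eq:L}.
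\end{theorem}

The set $\mathcal L$ does not depend on the map. No closeness to an integrable map is assumed, and analyticity is needed only near the graph.

For a $1$-periodic function $\phi$, put $F_\phi(x,y)=(x+y,\ y+\phi(x+y))$.

\begin{theorem}[Every larger class]\label{thm:B}
Let $(m_k)_{k\ge0}$ be positive numbers tending to infinity, and let $\varepsilon_0>0$. There is a periodic $\phi\in C^\infty$ of mean zero, with
\begin{equation}\label{eq:DC}
 \|\phi^{(k)}\|_\infty\le\varepsilon_0\,k!\,m_k^{\,k}\qquad(k\ge0),
\end{equation}
such that $F_\phi$ has an invariant graph which is not differentiable and whose rotation number belongs to $\mathcal L$. The dynamics on the graph can be required to be minimal. Alternatively, it can be required to have a wandering interval.
\end{theorem}

\begin{remark}[Sharpness]
If $(m_k)$ is bounded, \eqref{eq:DC} implies analyticity, and Theorem~\ref{thm:A} excludes both kinds of example. Thus each theorem shows that the regularity in the other is optimal. The choice $m_k=\log(k+2)$ gives a quasianalytic class contained in every Gevrey class.
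\end{remark}

\vspace{1ex}\paragraph{\bf Method of proof.}
Both proofs pass through invariant graphs of rational rotation number, whose arcs are unsplit separatrices.
\begin{itemize}[leftmargin=*,itemsep=.4em]
\item \emph{Complex heteroclinic orbits.} The twist condition gives a maximum principle for the imaginary parts of a complex orbit $(x_j)$. From it we deduce that the sum $\sum_jx_j$ maps a family of heteroclinic orbits conformally into a strip, filling it up to a polar set. The width of the strip does not depend on the period. This bounds the distortion, and compactness carries the bound to nearby irrational rotation numbers. Maps that preserve a half-plane play a similar part in the complex bounds of one-dimensional dynamics \cite{dFdM}. An earlier complex-analytic obstruction to unsplit separatrices is Ushiki's theorem on entire maps \cite{Ush}.

\item \emph{Amplification near a saddle.} After rescaling, an arbitrarily small perturbation changes the return map near an unsplit separatrix by a prescribed amount. This is the classical separatrix map; see \cite{KK,KW} for its recent use with invariant circles. We use it to create a new periodic orbit with a very large multiplier, which inherits the old corner.

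\item \emph{Analytic gluing.} The new separatrices are made to coincide exactly by solving a nonlinear Cousin problem on one small disc. The problem is related to Forstneri\v c's splitting lemma \cite{For}, and we solve it with Cauchy integrals along a moving arc. The correction is holomorphic in a thin strip, and it tends to zero while that strip stays fixed. It is therefore small in every norm of the form \eqref{eq:DC}.
\end{itemize}

\vspace{1ex}\paragraph{\bf Questions of Mather and remaining cases.}
Theorem~\ref{thm:B} answers Mather's two questions, and that of Fayad and Krikorian, affirmatively in every Denjoy--Carleman class larger than the analytic one. Theorem~\ref{thm:A} answers all three negatively in the analytic class for a generic rotation number in the sense of Baire.

The analytic problem is not solved in full. The set $\mathcal L$ consists of Liouville numbers and has measure zero, and the function $\varepsilon$ is obtained by compactness and is not explicit. Our argument says nothing about analytic maps at Diophantine rotation numbers.

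\vspace{1ex}\paragraph{\bf Organization of this work.}
Section~\ref{sec:pre} collects the preliminaries. Sections~\ref{sec:ends} and~\ref{sec:complex} prove the distortion bound used in Theorem~\ref{thm:A}. Sections~\ref{sec:pass}--\ref{sec:real} carry out one step of the construction for Theorem~\ref{thm:B}. Both proofs are completed in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Generating functions and the Herman--Mather formula}
Let $D^0(\T)$ be the set of increasing homeomorphisms of $\R$ commuting with $x\mapsto x+1$. Near an invariant graph of an analytic twist map, $(x,x')$ are coordinates. The closed form $y'dx'-y\,dx$ has zero period on the graph. It thus equals $dh$ for an analytic function $h(x,x')$ with $\partial_{12}h<0$. The orbit equation is
\begin{equation}\label{eq:EL}
 \partial_2h(x_{j-1},x_j)+\partial_1h(x_j,x_{j+1})=0,
\end{equation}
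and the graph is given by $u(x)=-\partial_1h(x,g(x))$.

For an integer $K\ge1$, let $\mathcal C_K$ be the set of pairs $(h,g)$ with these properties:
\begin{itemize}[leftmargin=*]
\item $g\in D^0(\T)$, and $g^{\pm1}$ are $K$-Lipschitz;
\item $h$ is holomorphic on
\[
 \Omega=\{(z,z'):\ |\Im z|,\ |\Im z'|,\ |\Re z'-g(\Re z)|<1/K\},
\]
real at real points, and invariant under translation by $(1,1)$;
\item $|h|\le K$ and $\Re\partial_{12}h\le-1/K$ on $\Omega$;
\item $(g^j(x))_j$ solves \eqref{eq:EL} for every real $x$.
\end{itemize}
Every invariant graph of an analytic twist map gives an element of some $\mathcal C_K$. By the theorems of Ascoli and Montel, a sequence in $\mathcal C_K$ with bounded rotation numbers has a subsequence converging in $\mathcal C_K$.

An \emph{orbit} is a solution of \eqref{eq:EL} with every $(x_j,x_{j+1})$ in $\Omega$. The horizontal and vertical slices of $\Omega$ are convex and $\Re\partial_{12}h<0$. Hence $F(x_{j-1},x_j)=(x_j,x_{j+1})$ defines an injective holomorphic map on an open subset of $\Omega$. It preserves $\partial_{12}h\,dx\wedge dx'$.

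For $F_\phi$, the orbit equation is $x_{j+1}+x_{j-1}=2x_j+\phi(x_j)$. If $g\in D^0(\T)$, the graph of $g-\Id$ is invariant exactly when the Herman--Mather formula
\begin{equation}\label{eq:HM}
 g+g^{-1}=2\Id+\phi
\end{equation}
holds \cite{Her,Mat}. In that case $\phi$ has mean zero, and $g^{\pm1}$ are Lipschitz with constant $2+\|\phi'\|_\infty$.

\subsection{Jacobi fields}
Let $(h,g)\in\mathcal C_K$ and $x_j=g^j(x)$. A \emph{Jacobi field} along $(x_j)$ is a real solution of the linearization of \eqref{eq:EL},
\[
 c_{j-1}P_{j-1}+c_jP_{j+1}=d_jP_j,\qquad c_j=-\partial_{12}h(x_j,x_{j+1}).
\]
The quantities $c_j$, $1/c_j$ and $|d_j|$ are bounded in terms of $K$. For a positive field, the same is therefore true of $P_{j\pm1}/P_j$. The following lemma is standard; part (ii) is a form of the criterion used in \cite{Ar09,W1}.

\begin{lemma}\label{lem:jac}
\leavevmode
\begin{enumerate}
\item If $y<z$ tend to $x$, the sequences $\bigl((g^jz-g^jy)/(z-y)\bigr)_j$ have limit points, and all of these are positive Jacobi fields.
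\item Suppose that $P$ is a positive field and $\sum1/(P_jP_{j+1})$ diverges in both directions. Then every positive field is a multiple of $P$.
\item If $x_q=x+p$, the monodromy has eigenvalues $\lambda^{\pm1}$ with $\lambda\ge1$. Every positive field satisfies $\lambda^{-1}\le P_q/P_0\le\lambda$, and no nonzero field vanishes at both $0$ and $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), subtract the two orbit equations and use the Lipschitz bounds. If $P$ is positive and $Q$ is any field, constancy of the Wronskian gives
\[
 \frac{Q_{j+1}}{P_{j+1}}-\frac{Q_j}{P_j}=\frac{\mathrm{const}}{c_jP_jP_{j+1}}.
\]
This proves (ii) and the last assertion of (iii). Finally, the positive sequence $y_k=P_{kq}$ solves $y_{k+1}+y_{k-1}=\tau y_k$ on $\Z$, where $\tau$ is the trace of the monodromy. This forces $\tau\ge2$ and $y_k=A\lambda^k+B\lambda^{-k}$ with $A,B\ge0$.
\end{proof}

\subsection{A maximum principle}

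\begin{lemma}\label{lem:max}
\leavevmode
\begin{enumerate}
\item Along a real orbit, the sign of $x_{j+1}-g(x_j)$ is constant.
\item If an orbit satisfies $\Im x_j\ge0$ for all $j$ and one $x_i$ is real, then the whole orbit is real.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), subtract from \eqref{eq:EL} the same equation for $(g^{-1}x_j,x_j,gx_j)$ and use $\partial_{12}h<0$. For (ii), integrate $\partial_{12}h$ along vertical segments. Since $x_i$ is real, this gives
\[
 \Im\partial_1h(x_i,x_{i+1})\le-K^{-1}\Im x_{i+1},\qquad
 \Im\partial_2h(x_{i-1},x_i)\le-K^{-1}\Im x_{i-1}.
\]
The left sides have sum zero. Thus $x_{i\pm1}$ are real, and we conclude by induction.
\end{proof}

\section{The ends of a heteroclinic arc}\label{sec:ends}

In this section and the next, $(h,g)\in\mathcal C_K$ has rotation number $p/q$, in lowest terms. Put $G=g^q-p$ and $\Pi=F^q-(p,p)$. A \emph{gap} is a component $(a,b)$ of $\{G\ne\Id\}$. After the reflection $x\mapsto-x$, we may assume that $G>\Id$ on it. Write $a_j=g^j(a)$ and $b_j=g^j(b)$.

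We need a complex parametrization of the arc near each end. The ends may be degenerate fixed points of $\Pi$. Stable curves of such points are studied in \cite{Fon,Hak}, and we give the short argument needed here.

\begin{lemma}\label{lem:ends}
There are a number $\omega^+\in(0,\infty]$, a convex open set $D^+$, and forward orbits $(x^+_j(t))_{j\ge0}$ depending holomorphically on $t\in D^+$, with the following properties.
\begin{enumerate}
\item We have $D^++1\subset D^+$ and $\bigcup_k(D^+-k)=\C$. Moreover, $x^+_{j+q}(t)=x_j^+(t+1)+p$ and $\partial_tx_0^+\ne0$. Real values of $t$ give the $g$-orbits of the points in a left neighborhood of $b$.
\item Locally uniformly, $x_j^+-b_j\to0$ and $\sum_j|\partial_tx_j^+|$ converges.
\item For $t$ in a compact set and all large $j$, the number $\Im x_j^+(t)$ has the sign of $\sin(\pi\Im t/\omega^+)$. If $\omega^+=\infty$, it has the sign of $\Im t$.
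\end{enumerate}
If $\omega^+<\infty$, the orbit of $b$ is a saddle, and the line $\Im t=\omega^+$ parametrizes the stable branch to the right of $b$. There is an analogous family of backward orbits $(x_j^-(t))_{j\le0}$ at $a$, with a number $\omega^-$.
\end{lemma}

\begin{proof}
Let $\lambda\ge1$ be the multiplier of the orbit of $b$.

Suppose first that $\lambda>1$. The graph to the left of $b$ is a branch of the stable manifold, and its tangent field is positive by Lemma~\ref{lem:jac}(i). Linearizing the dynamics on the stable manifold gives
\[
 x_j^+(t)=b_j+k_j(-\lambda^{-t})\qquad(0\le j<q),
\]
where $k_j$ is real-analytic, $k_j(0)=0$ and $k_j'(0)>0$. All the assertions follow, with $\omega^+=\pi/\log\lambda$.

Suppose now that $\lambda=1$. By Lemma~\ref{lem:jac}(iii), $s=b-x_0$ and $y=x_q-p-x_0$ are local coordinates. In them $\Pi$ reads
\[
 s'=s-y,\qquad y'=y+\Psi(s',y).
\]
Since the determinant at the origin is $1$ and the trace is $2$, we have $d\Psi(0)=0$. Put $\Psi_0=\Psi(\cdot,0)$. Invariance of an analytic area form gives $\partial_y\Psi(s,0)=O(\Psi_0(s))$. Therefore
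\[
 \Psi(s,y)=\Psi_0(s)(1+O(y))+O(y^2).
\]

\emph{The real arc.} Along an orbit $(s_k,y_k)$ on the arc, $y_k>0$ and $\sum_{i\ge k}y_i=s_k\to0$. If $\Psi_0\ge0$ to the right of $0$, then $y_{k+1}\ge y_k(1-Cy_k)$, and $y_k$ cannot tend to zero. Hence $\Psi_0(s)=-cs^\nu(1+O(s))$ with $c>0$ and $\nu\ge2$.

Write $y_{k+1}=\theta_ky_k-c(1+o(1))s_{k+1}^\nu$ with $\theta_k=1+O(y_k)$. Then $\tilde y_k=y_k\prod_{i\ge k}\theta_i\sim y_k$ satisfies $\tilde y_k-\tilde y_{k+1}\sim cs_{k+1}^\nu$. Multiply by $\tilde y_k+\tilde y_{k+1}$ and sum to obtain
\[
 y_k^2\sim c\sum_{i\ge k}s_{i+1}^\nu(s_i-s_{i+2}).
\]
This gives $y_k=O(s_k^{3/2})$, so $s_{k+1}/s_k\to1$ and the right side is a Riemann sum. All the estimates are uniform on the arc. Thus $y\sim\eta s^\kappa$ there, where $\kappa=(\nu+1)/2$ and $\eta^2=c/\kappa$.

\emph{The complex extension.} Introduce $(z,\zeta)$ by $s^{1-\kappa}=(\kappa-1)\eta z$ and $y=\eta s^\kappa(1+\zeta)$. For $\Re z$ large and $|\zeta|<1/2$, the map becomes
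\[
 z'=z+1+\zeta+O(|z|^{-1}),\qquad
 \zeta'=\zeta+\frac Az(2\zeta+\zeta^2)+O(|z|^{-1-\delta}),
\]
with $A=\kappa/(\kappa-1)>1$ and $\delta=\min(1,1/(\kappa-1))$. Consider
\[
 V=\{|\arg(z-R)|<\pi/4,\ |\zeta|\le\epsilon\},
\]
with $\epsilon$ small and then $R$ large. For a point of $V$, the image $z'$ stays in the sector and $|z'|\ge|z|+1/2$. Also $|\zeta'|\ge(1+1/|z|)|\zeta|$ as soon as $|\zeta|\ge C|z|^{-\delta}$. By Cauchy's estimates, the cone field $|dz|\le|z||d\zeta|$ is invariant, and $|d\zeta'|\ge(1+1/|z|)|d\zeta|$ on it.

Fix $z_0$. By induction and the argument principle, the values $\zeta_0$ whose first $k$ iterates stay in $V$ form a disc, which $\zeta_k$ maps conformally onto $\{|\zeta|\le\epsilon\}$. These discs shrink to a point. The points that never leave $V$ therefore form a graph $\zeta=\psi(z)$. It is holomorphic, being the limit of the graphs $\{\zeta_k=0\}$. The growth estimate gives $\psi=O(|z|^{-\delta})$. This graph contains the real arc near $b$.

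On a smaller sector, the induced map $T(z)=z+1+O(|z|^{-\delta})$ satisfies $T'=1+O(|z|^{-1-\delta})$. Thus $t(z)=\lim(T^kz-T^kz_0)$ exists, where $z_0$ is real. It satisfies $t\circ T=t+1$ and $t'\to1$, so it can be inverted on a sector $D^+$.

As $t\to\infty$ in $D^+$, we have $ds/dt\sim-\mathrm{const}\cdot t^{-A}$ and $dy/ds\to0$. The direction $dy=0$ is that of the positive periodic Jacobi field $P$. Hence
\[
 \partial_tx_j^+(t)\sim\mathrm{const}\cdot P_j\,t^{-A}\qquad(0\le j<q),
\]
with a positive constant. This gives (i) and (ii). On horizontal strips the argument of $\partial_tx_j^+$ tends to zero, which gives (iii) with $\omega^+=\infty$.

The same proof applies to $\Pi^{-1}$ at $a$.
\end{proof}

\section{Complex heteroclinic orbits}\label{sec:complex}

The purpose of this section is the following bound, which does not depend on $q$.

\begin{proposition}\label{prop:dist}
On every gap, $G$ is analytic and $|\log G'|\le C_K:=256K(K+1)$.
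\end{proposition}

\subsection{The Riemann surface}
Consider the pairs $(t,t')\in\C^2$ for which there is a full orbit $(x_j)$ such that, for all large $k$,
\[
 x_{j-kq}+kp=x_j^-(t-k)\quad(j\le0),\qquad
 x_{j+kq}-kp=x_j^+(t'+k)\quad(j\ge0).
\]
Near each of its points, this set is the coincidence set of two immersed holomorphic curves. Its nonisolated points therefore form a Riemann surface $\Sigma$. Both $t$ and $t'$ are local coordinates on $\Sigma$, and each $x_j$ is a holomorphic function on it.

The orbits of the points of $(a,b)$ form a curve $\Sigma_\R\subset\Sigma$, parametrized by $t\in\R$. On it $\partial_tx_j>0$, because the maps $g^j$ are bi-Lipschitz. In particular, $G$ is analytic on the gap.

Let $(x_j^0)$ be one orbit in $\Sigma_\R$, and define
\[
 \Theta=\sum_{j\in\Z}(x_j-x_j^0),\qquad B=\Im\Theta=\sum_j\Im x_j,\qquad
 \Delta=\sup_j|\Re x_{j+1}-g(\Re x_j)|.
\]
By Lemma~\ref{lem:ends}(ii), $\Theta$ is holomorphic and $\Delta$ is continuous on $\Sigma$. On $\Sigma_\R$, the function $\Theta$ is increasing, and a telescoping sum gives
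\begin{equation}\label{eq:ell}
 \Theta(t+1)-\Theta(t)=\ell:=\sum_{j=0}^{q-1}(b_j-a_j)\le1.
\end{equation}
The inequality holds because these $q$ gaps are disjoint modulo one.

Put $\delta=1/(2K)$ and $w=\delta/(16(K+1))$. For $0<v\le w$, consider the subset of $\Sigma$ on which
\begin{equation}\label{eq:Y}
 0<\Im t<\omega^-,\quad 0<\Im t'<\omega^+,\quad \Im x_j>0\ \ (j\in\Z),\quad B<v,\quad\Delta<\delta.
\end{equation}
By Lemma~\ref{lem:ends}(iii), this set is open and contains a one-sided collar of $\Sigma_\R$. Let $Y_v$ be the component containing the collar, and let $\pi:\D\to Y_v$ be a universal covering.

\subsection{Boundary values}

\begin{lemma}\label{lem:bdry}
Along almost every radius, $\pi$ converges to a point of $\Sigma$. This point lies on $\Sigma_\R$, or satisfies $B=v$, or satisfies $\Delta=\delta$.
\end{lemma}
\begin{proof}
The functions $t\circ\pi$ and $t'\circ\pi$ have positive imaginary part. By Fatou's theorem they have finite limits along almost every radius. Along such a radius both tails of the orbit converge. The finitely many remaining terms stay in a compact subset of $\Omega$, since $0<\Im x_j<w$ and $\Delta<\delta$. The limit is therefore a point of $\Sigma$.

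A covering map has no radial limit inside its image. Hence one of the inequalities \eqref{eq:Y} fails at the limit. Assume that $B<v$ and $\Delta<\delta$ there. By Lemma~\ref{lem:ends}(iii), some $x_j$ is real, so the orbit is real by Lemma~\ref{lem:max}(ii). It follows that $\Im t\in\{0,\omega^-\}$ and $\Im t'\in\{0,\omega^+\}$. If $\Im t=0$, the orbit is that of a point of $(a,b)$. Then $t'$ is real too, and the limit lies on $\Sigma_\R$.

It remains to exclude $\Im t=\omega^-<\infty$. In that case the orbit lies on the unstable branch to the left of the saddle $a$. The invariant graph to the left of $a$ is either this branch or the stable one. In the first case $x_{j+1}=g(x_j)$. In the second, $x_{j+q}-p<x_j<G(x_j)$ for very negative $j$, so $x_{j+1}<g(x_j)$ for all $j$ by Lemma~\ref{lem:max}(i). In both cases $x_j<a_j$ for every $j$. This contradicts $x_j-b_j\to0$.
\end{proof}

\begin{lemma}\label{lem:side}
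On $Y:=Y_{w/2}$ we have $\Delta<\delta/2$.
\end{lemma}
\begin{proof}
Let $z\in Y_w$ satisfy $\Delta(z)=\delta/2$, and choose $\pi:\D\to Y_w$ with $\pi(0)=z$. The functions $f_j=x_j\circ\pi-x_j(z)$ have bounded imaginary part and vanish at $0$. For normalized measure on the unit circle,
\[
 \sum_j\int|f_j|^2=2\sum_j\int(\Im f_j)^2\le2\int\sum_j(\Im x_j\circ\pi)^2\le2w^2.
\]
Thus $\sup_j|f_j|\le4w$ on a set of measure at least $7/8$. On that set,
\[
 |\Delta\circ\pi-\delta/2|\le4w(K+1)=\delta/4.
\]
Since $\Delta=0$ on $\Sigma_\R$, Lemma~\ref{lem:bdry} gives $B\circ\pi=w$ almost everywhere on this set. By the mean value property, $B(z)\ge7w/8$.

So $\Delta$ omits the value $\delta/2$ on the connected set $Y\subset Y_w$. It tends to zero at $\Sigma_\R$, and the lemma follows.
\end{proof}

\subsection{Uniformization by the sum of the orbit}
Let $S=\{0<\Im\zeta<w/2\}$.

\begin{lemma}\label{lem:unif}
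The map $\Theta:Y\to S$ is injective, and the set of omitted values is polar.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:bdry} and~\ref{lem:side}, almost every radial limit of $\pi:\D\to Y$ lies on $\Sigma_\R$ or satisfies $B=w/2$. This has two consequences.

First, $\Theta\circ\pi$ becomes an inner function once $S$ is identified with the disc. By Frostman's theorem, a nonconstant inner function omits only a set of capacity zero \cite[Chap.~II, \S6]{Gar}.

Second, the harmonic measure of $\Sigma_\R$ in $Y$, seen from $z$, is $1-2B(z)/w$. This equals the harmonic measure of $\R$ in $S$, seen from $\Theta(z)$.

Suppose that $\Theta(z_1)=\dots=\Theta(z_N)=\zeta$, counting multiplicities. Lindel\"of's principle \cite{Hei} is the following inequality between Green functions:
\[
 \sum_{i=1}^N\mathcal G_Y(z,z_i)\le\mathcal G_S(\Theta(z),\zeta)\qquad(z\in Y).
\]
Both sides vanish on $\Sigma_\R$, which $\Theta$ maps diffeomorphically onto $\R$ by \eqref{eq:ell}. Compare the inward normal derivatives and integrate along $\Sigma_\R$. Each term becomes the corresponding harmonic measure, so
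\[
 N(1-2\Im\zeta/w)\le1-2\Im\zeta/w.
\]
Hence $N\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dist}]
The function $X=x_0\circ\Theta^{-1}$ takes values in the upper half-plane. It therefore extends across the closed polar set $S\setminus\Theta(Y)$. It is real on $\R$, so it extends by reflection to $\{|\Im\zeta|<w/2\}$, where $\Im X$ has the sign of $\Im\zeta$.

A function $z+a_2z^2+\cdots$ on $\D$ with this sign property satisfies $|a_2|\le2$ \cite[\S2.8]{Dur}. Hence $|X''/X'|\le8/w$ on $\R$. By \eqref{eq:ell}, $G(X(\zeta))=X(\zeta+\ell)$. Thus $|\log G'|\le8\ell/w\le C_K$.
\end{proof}

\section{Passages near a saddle}\label{sec:pass}

We turn to Theorem~\ref{thm:B}. A pair $(\phi,g)$ satisfying \eqref{eq:HM} is a \emph{saddle circle of type $p/q$} if:
\begin{itemize}[leftmargin=*]
\item $\phi$ is analytic and $g$ has rotation number $p/q$, in lowest terms;
\item $G=g^q-p\ge\Id$, and the fixed points of $G$ project to a single periodic orbit;
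\item this orbit is a saddle of $F_\phi$, with multiplier $\lambda>1$.
\end{itemize}
Fix a saddle circle and a gap $(a,b)$. Put $f=2\Id+\phi$ and $\mu=\lambda^{-1/q}$. The functions
\[
 U=\lim_{k\to\infty}\lambda^k(G^{-k}-a),\qquad V=\lim_{k\to\infty}\lambda^k(G^k-b)
\]
are analytic on $(a,b)$ and have positive derivatives. They satisfy $U\circ G=\lambda U$ and $V\circ G=V/\lambda$.

Call $(m,n)$ \emph{admissible} if $b_n=a+m$. The periodic orbit is ordered like an orbit of the rotation by $p/q$, so this means $qm-pn=1$. All limits below are taken as $n\to\infty$ through admissible pairs.

Let $P^s$ and $P^u$ be the positive stable and unstable Jacobi fields along $(b_j)$, normalized by $P_0^s=P_n^u=1$. Their Wronskian is
\[
 E=P_j^sP_{j+1}^u-P_{j+1}^sP_j^u\asymp\mu^n.
\]
The left and right derivatives of $g$ at $b_j$ are $P^s_{j+1}/P^s_j$ and $P^u_{j+1}/P^u_j$. As $j\to\infty$ and $n-j\to\infty$, respectively,
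\begin{equation}\label{eq:asym}
 g^j(x)-b_j\sim V(x)P_j^s,\qquad g^{j-n}(x'+m)-b_j\sim U(x')P_j^u.
\end{equation}
These asymptotics hold on complex neighborhoods of compact subsets of $(a,b)$, and they can be differentiated.

Fix $c\in(a,b)$ and $J=[c,G(c)]$, and let $J'$ be a compact interval in the interior of $J$. For a small $\rho_0>0$, put
\[
 \mathcal K=\{z:\ |\Im z|<\rho_0,\ \Re z\notin J'+\Z\}.
\]
The intervals $g^j(J)$, $j\ne0$, avoid the interior of $J+\Z$. So if $\mathcal N$ is a thin complex neighborhood of $J$, the sets $g^j(\mathcal N)$, $j\ne0$, stay at a positive distance from the complement of $\mathcal K$. For a periodic function $\xi$, define
\[
 T^\pm\xi=\sum_{\pm j\ge1}(\xi\circ g^j)\,Dg^j,\qquad T\xi=\xi+T^+\xi+T^-\xi.
\]

\begin{lemma}\label{lem:pass}
Let $\mathcal N$ be thin enough and fix $M>0$. Let $n$ be large, let $x,x'\in\mathcal N$, and let $\xi$ be periodic and holomorphic on $\mathcal K$ with $|\xi|\le M$. Then the problem
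\[
 x_{j+1}+x_{j-1}=f(x_j)+E\xi(x_j)\quad(0<j<n),\qquad x_0=x,\quad x_n=x'+m,
\]
has a unique solution in a fixed $\ell^\infty$-neighborhood of
\[
 \tilde x_j=g^j(x)+g^{j-n}(x'+m)-b_j.
\]
We call this solution the \emph{passage} from $x$ to $x'$. It depends holomorphically on $(x,x',\xi)$ and satisfies $x_j=\tilde x_j+O(E)$. For real data, $\partial_xx_j$ and $\partial_{x'}x_j$ are positive for $0<j<n$. Finally, uniformly in the data,
\begin{align*}
 \mathcal P(x,x')&:=E^{-1}\bigl(x_1-g(x)\bigr)\longrightarrow V'(x)U(x')-T^+\xi(x),\\
 \mathcal Q(x,x')&:=E^{-1}\bigl(x_{n-1}-m-g^{-1}(x')\bigr)\longrightarrow U'(x')V(x)-T^-\xi(x').
\end{align*}
\end{lemma}

\begin{proof}
The two sequences in \eqref{eq:asym} are $O(\mu^j)$ and $O(\mu^{n-j})$. The error made by $\tilde x$ in the equation is controlled by their product and by $E\xi$, so it is $O(E)$. The errors in the boundary conditions are also $O(E)$.

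For $x\in J$, consider the Dirichlet operator $d\mapsto f'(g^jx)d_j-d_{j+1}-d_{j-1}$ on $j\ge1$. It is nonnegative, because $Dg^j(x)$ is a positive solution. Zero is outside its essential spectrum, because the limiting orbit is a saddle. Zero is not an eigenvalue, because the decaying solution $Dg^j(x)$ does not vanish at $j=0$. The operator is thus positive definite, uniformly in $x\in J$. The same holds on the negative half-line.

A partition of unity with slope $O(1/n)$ now shows that the Dirichlet operator along $\tilde x$ is uniformly positive definite. Its inverse has positive entries, which decay exponentially away from the diagonal \cite{DMS}. In particular the inverse is uniformly bounded on $\ell^\infty$, and this persists for $x,x'\in\mathcal N$. The implicit function theorem gives all the assertions except the two limits.

Put $P_j=Dg^j(x)$, $d_j=x_j-g^j(x)$ and $\mathcal W_j=P_jd_{j+1}-P_{j+1}d_j$. Then $\mathcal W_0=d_1$, $d_j=O(\mu^{n-j})$, and
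\[
 \mathcal W_j-\mathcal W_{j-1}=P_j\bigl(E\xi(x_j)+O(d_j^2)\bigr).
\]
Sum up to $k=\lfloor n/2\rfloor$. The right sides contribute $E\,T^+\xi(x)+o(E)$, while \eqref{eq:asym} gives $\mathcal W_k=EV'(x)U(x')+o(E)$. This proves the first limit. The second is obtained in the same way from the other end.
\end{proof}

By \eqref{eq:HM}, the successive passages between points $y_k\in\mathcal N$ form an orbit of $F_{\phi+E\xi}$ exactly when
\begin{equation}\label{eq:rec}
 \mathcal P(y_k,y_{k+1})+\mathcal Q(y_{k-1},y_k)=\xi(y_k)\qquad(k\in\Z).
\end{equation}
The left side depends on $\xi$ only through its restriction to $\mathcal K$. For $n=\infty$, we interpret \eqref{eq:rec} as the \emph{model recurrence}
\begin{equation}\label{eq:model}
 V'(y_k)U(y_{k+1})+U'(y_k)V(y_{k-1})=W(y_k),\qquad W=T\xi.
\end{equation}
The form $W\,dx$ is $G$-invariant, so $G$ maps solutions of \eqref{eq:model} to solutions.

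\section{Analytic gluing of the separatrices}\label{sec:glue}

\begin{proposition}\label{prop:glue}
Let $H_*\ge\Id$ be an increasing homeomorphism of $J$, and let $\epsilon>0$ and $\Lambda>1$. There are an interval $J'$ and numbers $\rho,M>0$ such that, for all large admissible $n$, there exist
\begin{itemize}[leftmargin=*]
\item a real periodic function $\xi_n$, holomorphic and bounded by $M$ on $\mathcal K\cup\{|\Im z|<\rho\}$, and
\item an increasing analytic diffeomorphism $H_n$ of an interval $J_n=[a',b']\subset\mathcal N$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item Every orbit of $H_n$ solves \eqref{eq:rec} with $\xi=\xi_n$.
\item $H_n>\Id$ inside $J_n$ and $H_n'(a')>\Lambda$. The graphs of $H_n$ and $H_*$ are within Hausdorff distance $\epsilon$.
\item In an interval about $G(a')$ whose radius does not depend on $n$, the only constant solution of \eqref{eq:rec} is $b'$.
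\end{enumerate}
\end{proposition}

The proof occupies this section.

\subsection{A model with a tangency}
Choose a smooth germ $W$ at $c$ with $W(c)=(UV)'(c)$. Then $c$ is a constant solution of \eqref{eq:model}, with linearized equation
\[
 U'V'\,(P_{k+1}+P_{k-1})=(W'-V''U-U''V)P_k.
\]
Choose $W'(c)$ so that this solution is a saddle with multiplier $2\Lambda$. Transport the germ $W\,dx$ to $G(c)$ by $G$.

The unstable curve to the right of $(c,c)$ and the stable curve to the left of $(Gc,Gc)$ are graphs with slopes $(2\Lambda)^{\pm1}$ at these points. Join them to form the graph of a smooth diffeomorphism $H$ of $J$. We can take $H$ uniformly close to $H_*$, with $H>\Id$ inside $J$.

On $J$, set $W=V'\cdot U\circ H+U'\cdot V\circ H^{-1}$. Near the ends this agrees with the chosen germs, so $W\,dx$ extends to a smooth $G$-invariant form on $(a,b)$. Take a smooth $\chi_0$ with compact support in $(a,b)$ and $\sum_k\chi_0\circ G^k=1$. Let $\xi_*$ be the periodic extension of $\chi_0W$. Then $T\xi_*=W$, and the orbits of $H$ solve \eqref{eq:model}.

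Fix $x_*$ inside $J$. Choose $J'\subset(H^{-1}x_*,H^2x_*)$ containing $[x_*,Hx_*]$ in its interior. If $\xi$ is $C^3$-close to $\xi_*$, the two saddles persist. Their unstable and stable curves are graphs of maps $H^u_\xi$ and $H^s_\xi$. These are $C^1$-close to $H$ on neighborhoods of $[c,x_*]$ and $[x_*,Gc]$, respectively. Near $x_*$, put
\[
 \sigma_\xi=V'\cdot(U\circ H_\xi^u-U\circ H^s_\xi).
\]
If $\eta$ is small and supported close to $x_*$, then \eqref{eq:model} gives $\sigma_{\xi_*+\eta}=\eta$ near $x_*$.

Take two such functions $\eta_1,\eta_2$ with independent $1$-jets at $x_*$. The map sending $(s_1,s_2)$ to the $1$-jet at $x_*$ of $\sigma_{\xi_*+s_1\eta_1+s_2\eta_2}$ is linear and invertible. Replace $\xi_*,\eta_1,\eta_2$ by sufficiently good trigonometric approximations. By Brouwer's theorem, the perturbed map still has a zero near the origin.

We obtain a real trigonometric polynomial $\xi_0$, as close to $\xi_*$ as we wish, for which the two curves are tangent at a point $(x_*,y_*)$. Let $\theta>0$ be their common slope there.

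\subsection{The matching equations}
Let $\xi=\xi_0+\eta$, where $\eta$ is small and holomorphic on $\mathcal K$, and let $n\le\infty$ be large. By the stable manifold theorem, every $x$ in a fixed complex neighborhood of $[c,x_*]$ has a backward solution $y_{-1}(x),y_{-2}(x),\dots$ of \eqref{eq:rec} converging to the left saddle. Similarly, every $y$ near $[y_*,Gc]$ has a forward solution $y_2(y),y_3(y),\dots$ converging to the right saddle. All these points lie in $\mathcal K$. They depend holomorphically on $\eta|_{\mathcal K}$ and converge uniformly as $n\to\infty$.

The unstable and stable curves are given by the remaining equations at $x$ and at $y$:
\begin{equation}\label{eq:AB}
\begin{aligned}
 \mathcal A(x,y)&:=\mathcal P(x,y)+\mathcal Q(y_{-1}(x),x)-\xi_0(x)=\eta(x),\\
 \mathcal B(x,y)&:=\mathcal P(y,y_2(y))+\mathcal Q(x,y)-\xi_0(y)=\eta(y).
\end{aligned}
\end{equation}
The functions $\mathcal A$ and $\mathcal B$ depend only on $\eta|_{\mathcal K}$. The values of $\eta$ near $x_*$ and $y_*$ are still at our disposal.

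For $n=\infty$ and $\eta=0$, we have $\partial_y\mathcal A=\partial_x\mathcal B=\gamma:=V'(x_*)U'(y_*)$ at $(x_*,y_*)$. Substitute
\[
 x=x_*+rs,\qquad y=y_*+\theta r(s+\beta),\qquad |s|,|\beta|<2,
\]
with $r>0$ small. The tangency gives
\begin{equation}\label{eq:lin}
 \mathcal A=\gamma\theta r\beta+O(r^2+\|\eta\|_{\mathcal K})+o(1),\qquad
 \mathcal B=-\gamma r\beta+O(r^2+\|\eta\|_{\mathcal K})+o(1),
\end{equation}
where $o(1)$ refers to $n\to\infty$. We seek $\eta$ and a function $\beta(s)$ such that both equations \eqref{eq:AB} hold for every $s\in\D$.

\subsection{Cauchy integrals along a moving arc}
Let $\mathcal E$ be the Banach space of holomorphic functions on $\D$ with finite norm $\|\psi\|=\sup|\psi|+\sup|\psi'|$. Choose a smooth real function $\chi$ on the unit circle with $\chi(\bar\zeta)=\chi(\zeta)$. We require $\chi=0$ for $\Re\zeta\le-1/2$ and $\chi=1$ for $\Re\zeta\ge1/2$. For $\psi,\beta\in\mathcal E$ with $\|\beta\|<1/10$, put
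\[
 L(z)=\frac1{2\pi i}\oint\frac{\chi\psi}{\zeta-z}\,d\zeta,\qquad
 R(z)=\frac1{2\pi i}\oint\frac{(1-\chi)\psi\,(1+\beta')}{\zeta+\beta(\zeta)-z}\,d\zeta.
\]
The function $L$ is holomorphic off the arc $\operatorname{supp}\chi$. The function $R$ is holomorphic off the image of $\operatorname{supp}(1-\chi)$ under $\Id+\beta$. Both are $O(\|\psi\|/|z|)$ at infinity. Because the second arc moves with $\beta$, composition with $\Id+\beta$ loses no derivative.

\begin{lemma}\label{lem:cauchy}
On $\D$, put $N=L+R\circ(\Id+\beta)-\psi$. Then $\|L\|\le C\|\psi\|$ and $\|N\|\le C\|\psi\|\|\beta\|$. Both depend holomorphically on $(\psi,\beta)$.
\end{lemma}
\begin{proof}
Since $\psi$ is holomorphic and $\chi$ is smooth, the Fourier coefficient of $\chi\psi$ of index $-k<0$ is $O(\|\psi\|k^{-3})$. The boundary values of $L|_\D$ therefore differ from the Lipschitz function $\chi\psi$ by a $C^1$ function. This proves the first bound.

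For the second, put
\[
 l(\zeta,s)=\log\Bigl(1+\frac{\beta(\zeta)-\beta(s)}{\zeta-s}\Bigr).
\]
Cauchy's formula gives
\[
 N(s)=\frac1{2\pi i}\oint(1-\chi)\,\psi\,\partial_\zeta l(\zeta,s)\,d\zeta.
\]
We have $|l|\le2\|\beta\|$ on $\D^2$. We also have $|\partial_sl|\le C\|\beta\|/(1-|\zeta|)$. This follows by direct differentiation if $|\zeta-s|\ge(1-|\zeta|)/2$, and from Cauchy's estimate otherwise.

Hence $\psi\,\partial_\zeta l$ and $\psi\,\partial_\zeta\partial_sl$ are $O(\|\psi\|\|\beta\|(1-|\zeta|)^{-2})$. Their $k$th Taylor coefficients in $\zeta$ are $O(\|\psi\|\|\beta\|(k+1)^2)$, uniformly in $s$. In $N$ and $N'$, these coefficients are paired with the rapidly decreasing Fourier coefficients of $1-\chi$. This proves the second bound.

Holomorphic dependence follows from the bounds and from holomorphy of the point values.
\end{proof}

Using symmetric summation over $k\in\Z$, define the periodic function
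\[
 \eta(z)=\gamma\theta r\sum_kL\Bigl(\frac{z+k-x_*}{r}\Bigr)+\gamma r\sum_kR\Bigl(\frac{z+k-y_*}{\theta r}\Bigr).
\]
For $\|\psi\|\le1$ we have $\|\eta\|_{\mathcal K}=O(r^2)$. On a fixed neighborhood of $x_*$, the function $\eta$ differs from $\gamma\theta rL((z-x_*)/r)$ by a holomorphic function of size $O(r^2)$. The corresponding statement holds at $y_*$ with the term containing $R$.

By \eqref{eq:lin}, the equations \eqref{eq:AB} on $\D$ become
\[
 \beta=L+\mathcal R_1,\qquad-\beta=R\circ(\Id+\beta)+\mathcal R_2.
\]
The remainders $\mathcal R_i\in\mathcal E$ are holomorphic in $(\psi,\beta)$. By Cauchy's estimates on the bidisc $|s|,|\beta|<2$, their norms are $O(r)+o(1)/r$. Adding the two equations, we obtain the equivalent system
\[
 \psi=-N-\mathcal R_1-\mathcal R_2,\qquad\beta=L+\mathcal R_1.
\]
Insert the right side of the first equation into the term $L$ of the second, which is linear in $\psi$. By Lemma~\ref{lem:cauchy}, the resulting holomorphic map sends the ball of radius $\tau$ in $\mathcal E^2$ into the ball of radius $C(\tau^2+r)+o(1)/r$.

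Choose $\tau$ small, then $r$ small, and then $n$ large. By Cauchy's estimates, the map is a contraction of the ball of radius $\tau/2$. Its fixed point is real on the real axis, by uniqueness. The numbers $\tau$ and $r$ do not depend on $n$.

\subsection{Closing the remaining interval}
The two arcs carrying the singularities of $L$ and $R$ stay away from $(-\infty,0]$ and $[0,\infty)$, respectively. Hence $\eta$ is holomorphic on a complex neighborhood of $[y_*,x_*+1]+\Z$ of radius comparable to $r$. On that neighborhood $|\eta|+|\eta'|=O(\tau)$.

The first equation in \eqref{eq:AB} thus defines a graph over such a neighborhood of $x\in[c,x_*]$. The second defines a graph over such a neighborhood of $y\in[y_*,Gc]$. Both are $C^1$-close to the corresponding curves for $\xi_0$. By the choice of $(\psi,\beta)$, they coincide near $(x_*,y_*)$.

Between the two saddles $a'$ and $b'$, their union is therefore the graph of an analytic diffeomorphism $H_n$ that is $C^1$-close to $H$. This proves (ii). Assertion (iii) holds because the saddle of the smooth model at $G(c)$ is nondegenerate and $a'$ is close to $c$.

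The maps $H_n^{\pm1}$ are holomorphic, with values in $\mathcal N$, on a neighborhood of $[x_*,H_nx_*]$ whose radius does not depend on $n$. On this neighborhood, define
\[
 \xi_n(x)=\mathcal P(x,H_nx)+\mathcal Q(H_n^{-1}x,x).
\]
By \eqref{eq:AB}, this agrees with $\xi_0+\eta$ near $x_*$ and near $H_nx_*$. Put $\xi_n=\xi_0+\eta$ along the rest of the circle and on $\mathcal K$. The resulting periodic function is holomorphic and bounded on a strip, uniformly in $n$.

We have changed $\xi$ only outside $\mathcal K$, so $\mathcal P$ and $\mathcal Q$ are unaffected. Equation \eqref{eq:rec} holds along the orbits of $H_n$: on $[x_*,H_nx_*]$ by definition, and elsewhere by \eqref{eq:AB}. This proves (i) and completes the proof of Proposition~\ref{prop:glue}.\qed

\section{Realization on the circle}\label{sec:real}

With $\xi_n$ and $H_n$ as above, put $\phi_n=\phi+E\xi_n$. Then $\phi_n\to\phi$ uniformly on a fixed complex strip. We write $g'_\pm$ for one-sided derivatives.

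\begin{proposition}\label{prop:step}
For large admissible $n$, there is a saddle circle $(\phi_n,g_n)$ of type $m/n$ with the following properties.
\begin{enumerate}
\item $g_n\to g$ uniformly. The interior of $J_n$ is a gap, and $g_n^n-m=H_n$ on it.
\item $\|g_n^n-m-\Id\|_\infty\le C\|H_n-\Id\|_\infty$.
\item For every periodic point $z$ of $g$, there are periodic points $z_n\to z$ of $g_n$ such that
\[
 \limsup_n|(g_n)'_\pm(z_n)-g'_\pm(z)|\le C/\Lambda.
\]
\end{enumerate}
The constant $C$ depends only on $g$ and $J$.
\end{proposition}

\begin{proof}
For $x\in J_n$ and $0\le j\le n$, let $X_j(x)$ be the $j$th term of the passage from $x$ to $H_nx$. Extend this to all $j\in\Z$ by $X_{j+n}=X_j\circ H_n+m$. Each sequence $(X_j(x))_j$ is an orbit of $F_{\phi_n}$. By Lemma~\ref{lem:pass}, each $X_j$ has positive derivative.

Put $\alpha_j=X_j(a')$. The shifted periodic orbit $(\alpha_{j+q}-p)_j$ starts at $G(a')+O(E)$. It is $O(\mu^{n/2})$-close to the sequence $\tilde x$ with both endpoints equal to $\alpha_q-p$. By uniqueness it is a passage, so $\alpha_q-p$ is a constant solution of \eqref{eq:rec}. By Proposition~\ref{prop:glue}(iii), this solution is $b'$. Consequently
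\[
 X_j(J_n)=[\alpha_j,\ \alpha_{j+q}-p].
\]

The intervals $X_{kq}(J_n)-kp$, $0\le k<n$, are consecutive. Their total length is $\alpha_{nq}-np-\alpha_0=qm-np=1$, and the indices $kq$ cover all residues modulo $n$. These intervals therefore tile the circle. The rule $g_n\circ X_j=X_{j+1}$ defines $g_n\in D^0(\T)$, and \eqref{eq:HM} holds for $(\phi_n,g_n)$. This pair is a saddle circle with multiplier $\lambda_n=H_n'(a')>\Lambda$.

Each half of a passage is $O(\mu^{n/2})$-close to an orbit of $g$. This proves (i).

Applying Cauchy's estimates to $x_j=\tilde x_j+O(E)$ gives
\begin{equation}\label{eq:der}
 \partial_xx_j=Dg^j(x)+O(E),\qquad\partial_{x'}x_j=Dg^{j-n}(x')+O(E).
\end{equation}
These derivatives are bounded in terms of $g$ and $J$. Since $g_n^n(X_jx)-m=X_j(H_nx)$, assertion (ii) follows.

For $0\le j\le n$, the unstable and stable Jacobi fields along $(\alpha_j)$ are $\partial_xx_j+\lambda_n^{\pm1}\partial_{x'}x_j$. For $j=n/2+O(1)$, equations \eqref{eq:asym} and \eqref{eq:der} show that they equal
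\[
 (1+o(1))\bigl(V'(a')P_j^s+\lambda_n^{\pm1}U'(a')P_j^u\bigr).
\]
Replacing $j$ by $j+q$ divides $P_j^s/P_j^u$ by $\lambda^2$. We may thus choose $j=n/2+O(1)$ such that $b_j\equiv z$ modulo one and
\[
 \lambda^{-1}\le\frac{V'(a')P_j^s}{U'(a')P^u_j}\le\lambda.
\]
Put $z_n=\alpha_j-b_j+z$, so that $z_n\to z$. The derivatives $(g_n)'_\pm(z_n)$ are the ratios of consecutive terms of the two fields. Up to $o(1)$, each is a convex combination of $g'_+(z)$ and $g'_-(z)$, in which the derivative from the opposite side has weight at most $\lambda/\Lambda$. This proves (iii).
\end{proof}

\section{Proofs of the two theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
First let $(h,g)\in\mathcal C_K$ have rotation number $p/q$. We claim that every positive Jacobi field along an orbit of $g$ satisfies
\begin{equation}\label{eq:field}
 |\log(P_q/P_0)|\le C_K.
\end{equation}
If the orbit starts at a point $x$ of a gap, the field $Dg^j(x)$ tends to zero in both directions. By Lemma~\ref{lem:jac}(ii) it is the only positive field up to a factor, and Proposition~\ref{prop:dist} applies. If the orbit is periodic with multiplier $\lambda=1$, use Lemma~\ref{lem:jac}(iii). If $\lambda>1$, the point is an end of a gap, and $G'$ tends to $\lambda^{\pm1}$ there. Thus $\log\lambda\le C_K$, and Lemma~\ref{lem:jac}(iii) again gives \eqref{eq:field}.

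Next, for each $K$ and $q$ there is $\varepsilon(K,q)>0$ with the following property. If $(h,g)\in\mathcal C_K$ has rotation number within $\varepsilon(K,q)$ of a reduced fraction $p/q$, then \eqref{eq:field} holds with $C_K+1$ in place of $C_K$.

To see this, suppose that there is a sequence of counterexamples whose rotation numbers approach such fractions. After changing lifts and passing to a subsequence, $p$ is fixed. The pairs $(h,g)$ then subconverge in $\mathcal C_K$, and so do the base points modulo one and the fields normalized by $P_0=1$. The limit field is positive, because the ratios $P_{j\pm1}/P_j$ are bounded in terms of $K$. The limit has rotation number $p/q$ and violates \eqref{eq:field}, a contradiction.

Define
\[
 \varepsilon(q)=\min\bigl(q^{-q},\ \varepsilon(1,q),\dots,\varepsilon(q,q)\bigr).
\]
Consider an invariant graph of an analytic twist map with rotation number in $\mathcal L$, and choose $K$ with $(h,g)\in\mathcal C_K$. For every denominator $q\ge K$ in \eqref{eq:L}, all positive Jacobi fields satisfy
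\[
 |\log(P_{\pm q}/P_0)|\le C_K+1.
\]
There are infinitely many such $q$, so $\sum1/(P_jP_{j+1})$ diverges in both directions. By Lemma~\ref{lem:jac}(i) and (ii), the quotients $(g(z)-g(y))/(z-y)$ have a limit as $y,z\to x$, for every $x$. Hence $g$ is $C^1$, and so is $u(x)=-\partial_1h(x,g(x))$.

The bound now reads $\|\log Dg^q\|_\infty\le C_K+1$. For every interval $I$ we obtain $|g^q(I)|\ge e^{-C_K-1}|I|$ for infinitely many $q$. Thus no interval is wandering, and $g$ is conjugate to a rotation by Poincar\'e's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\|\phi\|_*=\sup_k\|\phi^{(k)}\|_\infty/(k!\,m_k^k)$. Since $m_k\to\infty$, Cauchy's estimates give, for every $\rho>0$,
\begin{equation}\label{eq:norm}
 \|\phi\|_*\le C_\rho\sup_{|\Im z|<\rho}|\phi(z)|.
\end{equation}

\emph{The initial map.} We start from one of Suris's integrable maps \cite{Sur}. Let $M$ be the analytic diffeomorphism of $\R$ that fixes the integers and satisfies $\tan(\pi M(x)/2)=\lambda\tan(\pi x/2)$, where $\lambda>1$. Then $M(x+1)=M^{-1}(x)+1$, so $\phi_0=M+M^{-1}-2\Id$ is periodic. Let $g_0\in D^0(\T)$ agree with $M$ on $[0,1]$.

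The pair $(\phi_0,g_0)$ is a saddle circle of type $0/1$. The derivative of $g_0$ jumps by $2d:=\lambda-\lambda^{-1}$ at $z_0=0$. By \eqref{eq:norm}, we have $\|\phi_0\|_*<\varepsilon_0/2$ if $\lambda$ is close to $1$.

\emph{The induction.} We construct saddle circles $(\phi_i,g_i)$ of types $p_i/q_i$. Each has a periodic point $z_i$ at which $g_i'$ jumps by more than $d$. At stage $i$, choose $0<\delta_i<2^{-i}$ such that $(g,z)=(g_i,z_i)$ satisfies the following two conditions, in which $\operatorname{rot}$ denotes the rotation number:
\begin{equation}\label{eq:open}
 \frac{g(z+\delta_i)-g(z)}{\delta_i}-\frac{g(z)-g(z-\delta_i)}{\delta_i}>d,
 \qquad|\operatorname{rot}(g)-p_i/q_i|<\varepsilon(q_i).
\end{equation}
These conditions are open for the uniform topology on $(g,z)$. Choose a closed ball $\mathcal U_i$ about $(g_i,z_i)$, of radius less than $2^{-i}$, on which they hold. For $i\ge1$, take it inside $\mathcal U_{i-1}$.

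Apply Propositions~\ref{prop:glue} and~\ref{prop:step} to $(\phi_i,g_i)$. The choices of $c$, $H_*$ and $\epsilon$ are specified below. Take $\Lambda$ so large that the jump at the new periodic point $z_{i+1}$ still exceeds $d$. Then take $n=q_{i+1}>q_i$ so large that $(g_{i+1},z_{i+1})$ lies in the interior of $\mathcal U_i$ and
\[
 \|\phi_{i+1}-\phi_i\|_*<2^{-i-2}\varepsilon_0.
\]
The last inequality can be achieved by \eqref{eq:norm}, because the strip does not depend on $n$.

\emph{The limit.} The functions $\phi_i$ converge to a function $\phi$ satisfying \eqref{eq:DC}. The maps $g_i$ are uniformly bi-Lipschitz, and $(g_i,z_i)$ converges to a pair $(g,z)$ belonging to every $\mathcal U_i$. Formula \eqref{eq:HM} passes to the limit, so $F_\phi$ preserves the graph of $g-\Id$.

By the first condition in \eqref{eq:open}, $g$ is not differentiable at $z$. The fractions $p_i/q_i$ increase strictly to $\alpha=\operatorname{rot}(g)$. By the second condition, $0<\alpha-p_i/q_i<\varepsilon(q_i)\le q_i^{-q_i}$. Hence $\alpha$ is irrational and belongs to $\mathcal L$.

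\emph{Minimal dynamics.} At each stage take any $c$ and put $H_*=\Id$. By Proposition~\ref{prop:step}(ii), a small enough $\epsilon$ ensures that $g=g_i$ satisfies
\[
 \|g^{q_i}-p_i-\Id\|_\infty<2^{-i}\qquad(i\ge1).
\]
Include this open condition in the choice of $\mathcal U_i$. For the limit map, $g^{q_i}-p_i\to\Id$ uniformly. So $g$ has no wandering interval and is minimal.

\emph{A wandering interval.} Put $G_i=g_i^{q_i}-p_i$. Choose $I=[e,e']\subset(0,1)$ with $e<e'<G_0(e)$. Suppose inductively that $I$ lies in a gap of $g_i$ and that $G_i(e)>e'$.

Take $c<e$ in that gap with $G_i(c)>e'$. Take $H_*$ with $H_*(e)>e'$, and take $\epsilon$ small. By Proposition~\ref{prop:step}(i), $I$ lies in a gap of $g_{i+1}$ and $G_{i+1}(e)>e'$. For every $i$, the iterates of $I$ under $g_i$ are thus disjoint modulo one. Disjointness of their interiors passes to the uniform limit. The interior of $I$ is therefore a wandering interval of $g$.
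\end{proof}

\end{document}
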